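\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\m}{\mathsf{m}}
\newcommand{\p}{\partial}
\newcommand{\vp}{\varphi}
\newcommand{\jn}{\langle n\rangle}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\sgn}{sgn}

\title[Dispersion outside convex obstacles]{On pointwise dispersive estimates for the Schr\"odinger equation outside convex obstacles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the dimensions in which convexity of an obstacle guarantees the Euclidean $L^1\to L^\infty$ decay of the Dirichlet Schr\"odinger flow. In the plane this decay holds outside every compact convex set, with an absolute constant and with no assumption of smoothness or curvature. The same is true of the dispersive estimate for the wave equation, and scattered plane waves are bounded uniformly in the obstacle and the frequency. In every dimension $d\geq3$ the Schr\"odinger estimate fails, for both Dirichlet and Neumann conditions, outside some smooth convex body whose curvature is positive at all points but one.
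\end{abstract}
\maketitle

\section{Introduction}

Let $\K\subset\RR^d$, $d\geq 2$, be a compact convex set, let $\Omega=\RR^d\setminus\K$, and let $u=e^{-itH}f$ solve
\begin{equation}
(i\p_t+\Delta)u=0,\qquad u(0,\cdot)=f,\qquad u|_{\p\Omega}=0,
\end{equation}
so that $H$ is the nonnegative Dirichlet Laplacian on $\Omega$. In the absence of an obstacle, the basic fact about this flow is the dispersive estimate
\begin{equation}\label{disp}
\|e^{-itH}\|_{L^1(\Omega)\to L^\infty(\Omega)}\leq C|t|^{-d/2}.
\end{equation}
It implies $L^{p'}\to L^p$ decay and the Strichartz estimates \cite{KT}. Rays reflected by a convex body never refocus, so it is natural to ask whether \eqref{disp} survives.

Much of the theory of exterior domains was built to do without \eqref{disp}. For smooth obstacles of positive curvature, Smith and Sogge \cite{SS} and Ivanovici \cite{Iv10} proved Strichartz estimates for the wave and Schr\"odinger equations from the Melrose--Taylor parametrix. Local smoothing and virial identities give such estimates, with a loss or in a restricted range, for nontrapping obstacles \cite{BGT,PV,BSS}, and polygons are treated in \cite{BMW}. Blair \cite{B11,B14} showed that refined local smoothing, in thin collars of the boundary, controls the errors of a wave packet parametrix for both Dirichlet and Neumann conditions. All of these arguments average in time. Killip, Visan and Zhang \cite{KVZ} recorded \eqref{disp} for convex obstacles as an open question.

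The known pointwise results rest on smoothness and curvature. Radial data outside a ball were considered in \cite{LSZ}. Ivanovici and Lebeau \cite{IL} announced that \eqref{disp} and its wave analogue hold outside smooth obstacles of positive curvature in $\RR^3$, and that they fail outside a ball when $d\geq4$. Complete proofs for the ball are in \cite{Iv20}, and waves outside a circular cylinder in $\RR^3$ are treated in \cite{II}. This leaves the question open for general convex obstacles in dimensions two and three. We answer it in both.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that the following hold for every compact convex set $\K\subset\RR^2$.
\begin{enumerate}
\item $\|e^{-itH}\|_{L^1\to L^\infty}\leq C|t|^{-1}$ for all $t\neq0$.
\item If $\chi\in C_c^\infty((\frac12,2))$, $\mu>0$ and $t\in\RR$, then
\[
\|\chi(\sqrt H/\mu)e^{it\sqrt H}\|_{L^1\to L^\infty}\leq C\|\chi\|_{C^2}\,\mu^2(1+\mu|t|)^{-1/2}.
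\]
\item If $\xi\neq0$ and $e_\xi$ is the Dirichlet solution of $(\Delta+|\xi|^2)e_\xi=0$ for which $e_\xi-e^{ix\cdot\xi}$ is outgoing, then $\sup_\Omega|e_\xi|\leq C$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:counter}
For each $d\geq3$ there is a compact convex body $\K\subset\RR^d$ with $C^\infty$ boundary, whose second fundamental form is positive definite except at one point, such that
\[
\limsup_{t\to0}\ |t|^{d/2}\|e^{-itH}\|_{L^1\to L^\infty}=\infty .
\]
The same body has this property for the Neumann Laplacian.
\end{theorem}

Thus \eqref{disp} holds outside all convex obstacles precisely when $d=2$, and the curvature hypothesis of \cite{IL} in $\RR^3$ cannot be dropped at even one point. Theorem \ref{thm:main} covers polygons, segments, and obstacles with dense sets of corners. The supremum in (3) enters the error bounds for high frequency boundary element methods on convex polygons \cite{CL,HLM}. There the best estimate we know of is $O(|\xi|^{1/2}\log^{1/2}|\xi|)$ \cite{HLM}. We do not prove Theorem \ref{thm:main} for Neumann conditions, and Theorem \ref{thm:counter} says nothing about the wave equation.

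The proof of Theorem \ref{thm:main} begins by rotating the distance to the obstacle into the complex plane, a device of Sj\"ostrand--Zworski \cite{SZ} and Harg\'e--Lebeau \cite{HL}. A similar rotation appears in Vogler's formula for multiple knife edges \cite{V}. An outgoing wave at grazing angle $\theta$ then lives in a collar of width $(\lambda\theta)^{-1}$, and the curvature acts as a damping. We compare the scattered wave with the field of the mirror image of the source in the tangent line. The error has a source which is a bounded multiple of the curvature measure, whose mass is $2\pi$ for every obstacle. The explicit terms are integrated by parts in the manner of Rubinowicz \cite{R}. To estimate the error we write the Helmholtz equation as an evolution in the normal angle, a form in which the curvature is never differentiated. Far above the boundary it splits into two damped heat equations, as in the parabolic approximation of Leontovich and Fock \cite{F}, and Nash's method \cite{N} gives decay.

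Theorem \ref{thm:counter} does not come from the bright spot behind the obstacle used in \cite{IL}. We build a nearly flat convex mirror with many circular creases of geometrically increasing radii. Each crease diffracts onto the axis a wave as large as the free one, and the phases can be aligned. For a counterexample by reflection from a potential, see \cite{GV}.

\subsection*{Notation}
We write $A\lesssim B$ for $A\leq CB$, and $A\approx B$ when also $B\lesssim A$. In \S\ref{sec:plane} and the appendix, no implicit constant depends on $\K$. The letter $c$ denotes small positive constants, and $\jn=(1+n^2)^{1/2}$. Primes label a second object of the same kind, except on functions of one variable.

\section{Dispersive estimates in the plane}\label{sec:plane}

In this section we prove Theorem \ref{thm:main}. By complex conjugation we may take $t>0$.

\subsection{Preliminary reductions}
We may assume that $\p\Omega$ is smooth with positive curvature. Indeed, $\K$ is a decreasing intersection of such bodies $\K_j$. The spaces $H^1_0(\RR^2\setminus\K_j)$ increase to a dense subspace of $H^1_0(\Omega)$, so the Laplacians converge in the strong resolvent sense, and (1), (2) pass to the limit. For (3), a subsequence of the bounded solutions converges locally to a solution of the scattering problem for $\K$, which is unique by Rellich's theorem.

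Let $D$ be the diameter of $\K$, let $\delta(x)$ be the distance from $x$ to $\K$, and set $\delta=\min(\delta(x),\delta(y))$. Let $g(X)=\frac i4H_0^{(1)}(|X|)$, and let $G_\lambda$ be the kernel of $(H-\lambda^2-i0)^{-1}$. The kernel of $\chi(\sqrt H/\mu)e^{-itH}$ is
\begin{equation}\label{stone}
K_\mu(t,x,y)=\frac2\pi\int\chi(\lambda/\mu)e^{-it\lambda^2}\im G_\lambda(x,y)\,\lambda\,d\lambda .
\end{equation}
Let $K^{\rm w}_\mu$ be the wave kernel, obtained by replacing $e^{-it\lambda^2}$ by $e^{it\lambda}$.

\begin{theorem}\label{thm:redux}
Fix $\varepsilon\in(0,1]$, and call $\mu$ admissible for $(x,y)$ if $\mu D\leq1$ or $\mu\delta\geq\varepsilon$. With constants depending only on $\varepsilon$ and $\|\chi\|_{C^2}$,
\begin{equation}\label{redS}
\sum_\mu|K_\mu(t,x,y)|\lesssim t^{-1},
\end{equation}
the sum being over admissible dyadic $\mu\geq t^{-1/2}$. For every admissible $\mu$,
\begin{equation}\label{redW}
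|K_\mu^{\rm w}(t,x,y)|\lesssim\mu^2(\mu t)^{-1/2},\qquad |G_\mu(x,y)|\lesssim(\mu|x-y|)^{-1/2},
\end{equation}
provided $\mu t\geq1$ and $\mu|x-y|\geq20$ respectively.
\end{theorem}

Let us see that this suffices. The Dirichlet heat kernel is dominated by the free one. Hence a bounded function of $\sqrt H$ supported in $[0,C\mu]$ has kernel $O(\mu^2)$. This handles the frequencies $\lesssim t^{-1/2}$ in (1) and the case $\mu t\leq 1$ in (2). Next,
\begin{equation}\label{survive}
\int e^{-H/\mu^2}(z,y)\,dz\lesssim(\mu\delta(y))^{1/4}\qquad\text{if }\mu D\geq1 .
\end{equation}
To see this, let $\mu\delta(y)$ be small and put $r=\frac12(\delta(y)/\mu)^{1/2}$. The set $\K$ contains a segment of length $r$ issuing from the point nearest $y$. By the formula for harmonic measure in a slit disc, Brownian motion from $y$ leaves the disc of radius $r$ about that point without meeting the segment with probability $O((\delta(y)/r)^{1/2})$. It stays in this disc for time $\mu^{-2}$ with probability $O(\mu^2r^2)$.

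Fix a dyadic $\mu\geq\max(D^{-1},t^{-1/2})$, and let $\mathcal A<\infty$ be the supremum of $|K_\mu(t,x,y)|$ over all $x,y$ and all $\chi$ with $\|\chi\|_{C^2}\leq1$. Factoring out $e^{-H/\mu^2}$ on either side and using \eqref{survive} gives $|K_\mu(t,x,y)|\lesssim(\mu\delta)^{1/4}\mathcal A$. Choose the absolute constant $\varepsilon$ so that this is at most $\mathcal A/2$ when $\mu\delta<\varepsilon$. Then \eqref{redS} gives $\mathcal A\lesssim t^{-1}$. The inadmissible frequencies therefore contribute $t^{-1}\sum_{\mu\delta<\varepsilon}(\mu\delta)^{1/4}\lesssim t^{-1}$, and (1) follows. The same argument proves (2).

For (3) let $\mu=|\xi|$. Sending $y$ to infinity in \eqref{redW} bounds $e_\xi(x)$ when $\mu D\leq1$ or $\mu\delta(x)\geq\varepsilon$. The remaining points are absorbed as before, since $e_\xi$ is bounded and $e^{-H/\mu^2}e_\xi=e^{-1}e_\xi$.

The case $\mu D\leq1$ of Theorem \ref{thm:redux} is treated in the appendix, as is the contribution of the free Green function. From now on $\mu D\geq1$, $\mu\delta\geq\varepsilon$ and $\lambda\in[\mu/2,2\mu]$, and we study the scattered wave $g(\lambda(x-y))-G_\lambda(x,y)$. A function $e^{i\lambda L}A(\lambda)$ with $|A|+|\lambda A'|\lesssim A_0$ will be called a \emph{term of phase $L$ and size $A_0$}.

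\subsection{The lit/shadow decomposition}\label{sec:lit}
Let $z(\vp)$ be the boundary point with normal $\nu=(\cos\vp,\sin\vp)$ pointing into $\Omega$, and let $\tau=\p_\vp\nu$. Then $\p_\vp z=\rho\tau$, where $\rho$ is the radius of curvature, and $ds=\rho\,d\vp$ is arclength. Write
\[
z-y=a_y\tau+b_y\nu,\qquad r_y=|z-y|,\qquad \theta_y=|b_y|/r_y .
\]
We have $\p_\vp a_y=\rho-b_y$ and $\p_\vp b_y=a_y$. The \emph{lit arc} $I_y=\{b_y<0\}$ has length less than $\pi$. On it we write $a_y=r_y\sin\omega_y$, $|b_y|=r_y\cos\omega_y$, and find
\begin{equation}\label{omega}
\p_\vp\omega_y=1+\rho|b_y|r_y^{-2}\geq1 .
\end{equation}
The width of the relevant collar, measured in wavelengths, is
\[
h_y=1+\min\big(\theta_y^{-1},(\mu r_y)^{1/2}\big)\approx\min\big(\theta_y^{-1},(\mu r_y)^{1/2}\big).
\]
The same notation applies to $x$.

\begin{proposition}\label{prop:decomp}
The scattered wave is the sum of
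\begin{enumerate}
\item[(I)] boundedly many terms of phase $L$ and size $(\mu L)^{-1/2}$, where each $L$ is independent of $\mu$ and $L\geq\max(|x-y|,\delta)$;
\item[(II)] an integral over $\vp\in I_x\cap I_y$ of terms of phase $L=r_x+r_y$ and size $(\mu L)^{-1/2}k_\mu(\vp)$, where, with $r=\min(r_x,r_y)$ and $\vartheta=\omega_x+\omega_y$,
\[
k_\mu=(\mu r)^{-1/2}\big(\min(\theta_x^{-2},\theta_y^{-2},\mu r)+\min(\vartheta^{-2},\mu r)\big);
\]
\item[(III)] the remainder $\mathcal R$ defined in \eqref{kirch} below.
\end{enumerate}
\end{proposition}

\begin{proof}
Dilate by $\lambda$, so that the frequency is $1$ and $\rho,s,a,b,r$ are multiplied by $\lambda$. Set
\[
\zeta=e^{i\pi/4}n\quad(n\geq0),\qquad J=\rho+\zeta,\qquad Z=n\p_n .
\]
Consider a point $(a,B)$ with $B\geq0$ and length $r\gtrsim1$, and let $h=1+\min(r/B,r^{1/2})$. The complex distance $\varrho=(r^2+2B\zeta+\zeta^2)^{1/2}$ satisfies
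\[
0\leq\arg\varrho\leq\tfrac\pi4,\qquad|\varrho|\approx r+n,\qquad\im\varrho\gtrsim\frac{nB+n^2}{r+n},\qquad\Big|\frac{B+\zeta}{\varrho}\Big|\lesssim\frac{1+n/h}h .
\]
Also $g$ is $e^{i\varrho}$ times a symbol of order $-\frac12$ in $\varrho$. Hence, for each partial derivative $\p^\beta g$,
\begin{equation}\label{gest}
e^{-ir}(\p^\beta g)(a,B+\zeta)=O(r^{-1/2}e^{-cn/h}).
\end{equation}
This bound persists on applying powers of $Z$, or of $\lambda\p_\lambda$, which dilates $(a,B)$.

Let $g_x=g(\cdot-x)$, and let $w_x$ be the outgoing solution equal to $g_x$ on $\p\Omega$. The scattered wave is
\begin{equation}\label{green}
w_x(y)=\int_{\p\Omega}(w_x\p_\nu g_y-g_y\p_\nu w_x)\,ds .
\end{equation}
By convexity $(z-z')\cdot\nu\geq0$ for all $z'\in\p\Omega$. So \eqref{green} continues $w_x$ holomorphically to the points $z+\zeta\nu$, with exponential decay in $n$. The continuation is bounded in the sector $0\leq\arg\zeta\leq\frac\pi4$, by the usual estimates for layer potentials on a smooth curve. The same holds for all derivatives of $w_x$, so the continuation is smooth up to $\zeta=0$ and has the same Cauchy data there.

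At these points $\mathbf w_x=(w_x,\tau\cdot\nabla w_x)$ solves, with $F=0$, the system
\begin{equation}\label{sys}
\p_\vp u=Jp+F_1,\qquad\p_\vp p=-\p_\zeta(J\p_\zeta u)-Ju-F_0 .
\end{equation}
We call $F=(F_0,F_1)$ the source of $U=(u,p)$, and define
\[
(F|U)=\int(F_0u+F_1p)\,d\zeta,\qquad\W(U,U')=\int(pu'-up')\,d\zeta .
\]
Integration by parts in $\zeta$ gives
\begin{equation}\label{wronsk}
\p_\vp\W(U,U')=\rho\,(u'\p_\zeta u-u\p_\zeta u')|_{\zeta=0}+(F'|U)-(F|U').
\end{equation}

Our approximation to $\mathbf w_y$ is $V_y=(g,g_1)(a_y,|b_y|+\zeta)$, where subscripts on $g$ denote partial derivatives. It is the incident field off $I_y$, and its mirror image on $I_y$. It is Lipschitz in $\vp$, and its first component equals $g_y$ at $\zeta=0$. Using $X_1g_2=X_2g_1$ and $g_{11}+g_{22}+g=0$, one computes that it solves \eqref{sys} with source
\begin{equation}\label{Fy}
F^y=1_{I_y}\cdot\big(2\zeta g_{11}-2g_2,\,-2\zeta g_1\big)(a_y,|b_y|+\zeta).
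\end{equation}
Hence $U_x=\mathbf w_x-V_x$ has source $-F^x$, and its first component vanishes at $\zeta=0$. Integrate \eqref{wronsk} for the pair $V_y,\mathbf w_x$ over a period and subtract the result from \eqref{green}. We obtain
\begin{equation}\label{kirch}
w_x(y)=\int_{I_y}\big(2\rho g_x\p_\nu g_y+(F^y|V_x)\big)d\vp+\mathcal R,\qquad\mathcal R=\int_{I_y}(F^y|U_x)\,d\vp .
\end{equation}

Put $j^\pm=g_x\p_\nu g_y\pm g_y\p_\nu g_x$. On $I_y\setminus I_x$, \eqref{wronsk} reads $\p_\vp\W(V_y,V_x)=-\rho j^+-(F^y|V_x)$. So the first integral in \eqref{kirch} equals
\begin{equation}\label{three}
\int_{I_y}j^-ds+\int_{I_x\cap I_y}\big(\rho j^++(F^y|V_x)\big)d\vp-\int_{I_y\setminus I_x}\p_\vp\W(V_y,V_x)\,d\vp .
\end{equation}
By \eqref{gest}, a value of $\W(V_y,V_x)$ is a term of size
\[
(r_xr_y)^{-1/2}\min(h_x,h_y)\lesssim(r_x+r_y)^{-1/2},
\]
so it is of type (I). Likewise $(F^y|V_x)$ has size $(r_xr_y)^{-1/2}\min(h_x,h_y)^2$, as required in (II).

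To treat $j^\pm$, let $X,Y$ be nonzero vectors which are not opposite in direction. Choose a positive orthonormal frame $(\nu_0,\tau_0)$ with $X\cdot\nu_0>0$ and $Y\cdot\nu_0>0$, and set
\[
\Theta(X,Y)=\int\tau_0\cdot\mathbf j(\zeta\nu_0)\,d\zeta,\qquad\mathbf j(\xi)=g(X+\xi)\nabla g(Y+\xi)-g(Y+\xi)\nabla g(X+\xi).
\]
The field $\mathbf j$ is holomorphic and divergence free. It follows that $\Theta$ does not depend on the frame, and is therefore invariant under rotations. It also follows that the derivative of $\Theta$ under a common translation of $X,Y$ in the direction $\tau$ is $\nu\cdot\mathbf j(0)$. When $X,Y$ have lengths $r_x,r_y$, the values of $\Theta$, and its one-sided limits at opposite vectors, are of type (I) by \eqref{gest}. Now $\rho j^-=\p_\vp\Theta(z-x,z-y)$, except at the two or fewer points where $z$ lies on the segment $[x,y]$. So the first integral in \eqref{three} is of type (I).

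On $I_x\cap I_y$ take $X=z-x$ and $Y=a_y\tau-b_y\nu$. As $\vp$ varies, the coordinates of $X$ and $Y$ in the frame $(\tau,\nu)$ undergo a common translation by $\rho\tau$, together with rotations at unit speed in opposite senses. Therefore
\[
\p_\vp\Theta(X,Y)=-\rho j^+\pm2\Theta_{\rm rot},
\]
where $\Theta_{\rm rot}$ is the derivative under rotation of $Y$ alone. The angle between $X$ and $Y$ is $\pi-|\vartheta|$, and by \eqref{omega} $\vartheta$ vanishes at most once. Take $\nu_0$ along the bisector, so that $X\cdot\nu_0/|X|=Y\cdot\nu_0/|Y|=\sin(|\vartheta|/2)$. Since $g$ is radial, rotating $Y$ in $g(Y+\xi)$ has the same effect as rotating $\xi$ backwards, and this costs a factor $1+n$ in the integrand. By \eqref{gest}, $\Theta_{\rm rot}$ has size $(r_xr_y)^{-1/2}\min(\vartheta^{-2},r_x,r_y)$. Thus $\int\rho j^+d\vp$ consists of terms of types (I) and (II).
\end{proof}

\subsection{Decay estimates in the collar}\label{sec:collar}
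We now study \eqref{sys} with the condition $u(\vp,0)=0$, allowing $\vp$ to range over $\RR$. Here $\rho$ is smooth, positive and $2\pi$-periodic, $s=\int_0^\vp\rho$, and the perimeter $P=s(2\pi)$ is at least $1$. This holds after dilation because $\mu D\geq1$. We note that $\p_\zeta^2=-i\p_n^2$.

Eliminating $p$ leads to the form
\[
B(u,v)=\iint\big(J^{-1}u_\vp\bar v_\vp-iJu_n\bar v_n-Ju\bar v\big)\,dn\,d\vp .
\]
Its negative imaginary part dominates $\iint(\rho+n)|u_n|^2+n|u|^2$. So for each fixed $\rho$, Hardy's inequality shows that $\re B-C\im B$ is coercive when $C$ is large. Thus \eqref{sys} has a unique finite energy solution, on $\RR$ and on $\RR/2\pi\mathbb Z$.

Our sources will be smooth up to $n=0$, compactly supported in $\vp$ and rapidly decreasing in $n$, with $F_1(\vp,0)=0$. By elliptic regularity and conjugation with slowly varying weights, $U$ is then smooth and rapidly decreasing. We use these facts only to justify integrations by parts and the finiteness of norms.

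Let $m=n/\jn$, let $\|\cdot\|$ be the norm of $L^2(dn)$, and define
\begin{gather*}
\|U(\vp)\|_\beta=\sum_{i\leq1}\|\jn^{-\beta}(Z^iu,mZ^ip)\|,\qquad T_j(\vp)=\sum_{i\leq j}\|(Z^iu,mZ^ip)\|,\\
\|F\|_{\beta,j}=\sum_{i\leq j}\int\|\jn^\beta(Z^iF_0,m^{-1}Z^iF_1)\|\,d\vp,\\
\E_j(\vp)=\sum_{i\leq j}\int(\rho+n)|\p_nZ^iu|^2+\big(n+\rho\jn^{-2}\big)\big(|Z^iu|^2+|Z^ip|^2\big)\,dn .
\end{gather*}
For $h\geq1$, we call $F$ an \emph{$h$-source at $\vp_0$} if it is supported where $|\vp-\vp_0|\leq1$ and $|s-s_0|\leq1$, with $s_0=s(\vp_0)$, and
\[
\|F\|_{\beta,j}\leq C_jh^{\beta-1/2}\qquad\text{for }|\beta|\leq\tfrac75\text{ and all }j.
\]
Each estimate below uses finitely many of the $C_j$.

\begin{proposition}\label{prop:decay}
If $F$ is an $h$-source at $\vp_0$, then
\begin{gather}
\|U(\vp)\|_1\lesssim h^{-3/2}\Big(1+\frac{|s-s_0|}{h^2}\Big)^{-9/8}e^{-c|\vp-\vp_0|},\qquad\|U(\vp)\|_{-1}\lesssim h^{1/2}e^{-c|\vp-\vp_0|},\label{ptw}\\
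\int_{|s-s_0|\geq S}\E_1\,d\vp\lesssim\frac{h^{-1}}{1+S/h^2},\qquad\int_{|\vp-\vp_0|\geq S}\E_1\,d\vp\lesssim h^{-1}e^{-cS}\qquad(S\geq0).\label{tails}
\end{gather}
\end{proposition}

\begin{proof}
Take $\vp_0=s_0=0$, and fix $\alpha=\frac78$ and $\kappa=\alpha+\frac12$.

\smallskip
\emph{Step 1: energy and traces.} For real Lipschitz $\eta$, the system gives
\begin{equation}\label{flux}
\iint\eta\big(\bar J|p|^2-iJ|u_n|^2-J|u|^2\big)=\iint\big(-\eta_\vp p\bar u+i\eta_nJu_n\bar u+\eta(F_0\bar u-\bar F_1p)\big).
\end{equation}
The imaginary part of the bracket on the left is
\[
-(\rho+n/\sqrt2)|u_n|^2-(n/\sqrt2)(|u|^2+|p|^2).
\]
With Hardy's inequality this controls all of $\E_0$ except $\rho\jn^{-2}|p|^2$. That term is recovered from the real part of \eqref{flux}, with $\eta\jn^{-2}$ in place of $\eta$.

The function $Z^jU$ solves \eqref{sys} with source $Z^jF$ plus a linear combination of
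\[
(\p_n(\rho\p_nZ^iu),0),\quad(\p_n(n\p_nZ^iu),0),\quad(nZ^iu,0),\quad(0,nZ^ip),\qquad i<j.
\]
In \eqref{flux} these contribute $O(\int\E_{j-1}^{1/2}\E_j^{1/2}d\vp)$. Take $\eta=1$ and move the powers of $Z$ onto $F$ in the source term. By induction,
\[
E_j:=\int\E_j\,d\vp\lesssim\|F\|_{0,2j}\sup T_0 .
\]
Next, since $1-m^2=\jn^{-2}$ and $m^2/n\leq\jn^{-1}$, the equations give
\[
\p_\vp\|(u,mp)\|^2=2\re\int\big(Jp\bar u-m^2Ju\bar p-m^2\bar p\,\p_\zeta(J\p_\zeta u)\big)dn+\dots=O(\E_1)+\dots,
\]
where the dots stand for $2\re\int(F_1\bar u-m^2F_0\bar p)\,dn$. The same computation applies to $Z^jU$, with $\E_{j+1}$ in place of $\E_1$. Integrating from infinity gives $\sup T_0^2\lesssim\|F\|_{0,2}\sup T_0$, and then
\begin{equation}\label{energy}
E_j+\sup T_j^2\lesssim h^{-1}\qquad\text{for all }j.
\end{equation}
We shall also use interpolation in the variable $\log n$, which gives
\begin{equation}\label{interp}
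\E_j\lesssim\E_0^{1-j/N}\E_N^{j/N}\qquad(j\leq N).
\end{equation}

\emph{Step 2: decay in $\vp$.} Let $\varpi(n)$ be a smooth cutoff equal to $1$ for $n\leq1$ and $0$ for $n\geq2$. Let $\eta_0$ increase from $0$ to $1$ on $[0,2\pi]$. For $k\geq1$ use \eqref{flux} with
\[
\eta=\varpi\,\eta_0(2\pi s/P-2\pi k)+(1-\varpi)\,\eta_0(\vp-2\pi k).
\]
Since $|\eta_\vp|\lesssim\rho1_{n\leq2}+1_{n\geq1}$, the integral of $\E_0$ over $\vp\geq2\pi(k+1)$ is at most a constant times its integral over $[2\pi k,2\pi(k+1)]$. The same holds for negative $\vp$. So these tails decay geometrically. By \eqref{interp} and the bound on $\p_\vp\|(Z^ju,mZ^jp)\|^2$, we obtain the second half of \eqref{tails} and
\begin{equation}\label{expo}
T_j(\vp)\lesssim h^{-1/2}e^{-c_j|\vp|}.
\end{equation}

\emph{Step 3: a moment bound implies decay in $s$.} Let
\[
M=\sup_\vp\int_1^\infty n^\alpha(|u|+|p|)\,dn,\qquad\D(S)=\int_{|s|\geq S}\E_0\,d\vp .
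\]
We have $|u|\leq n^{1/2}\|u_n\|$ and $\alpha>\frac12$. So for two solutions $U,U'$ and any $k\geq1$, splitting at $n=k$ gives
\begin{equation}\label{nash}
\int|u||p'|\,dn\lesssim k^2\|u_n\|\,\|p'/\jn\|+k^{1/2-\alpha}\|u_n\|M' .
\end{equation}
Use \eqref{flux} with $\eta=\eta(s)$ vanishing for $|s|\leq S$ and equal to $1$ for $|s|\geq2S$. By \eqref{nash} and the Cauchy--Schwarz inequality,
\[
\D(2S)\lesssim\frac1S\int_{S\leq|s|\leq2S}\int|u||p|\,dn\,ds\lesssim\frac{k^2}S\D(S)+k^{1/2-\alpha}S^{-1/2}\D(S)^{1/2}M .
\]
Taking $k$ to be a small multiple of $S^{1/2}$, we get $\D(2S)\leq\frac14\D(S)+CM^2S^{-\kappa}$ for large $S$. As $\kappa<2$, iteration gives
\begin{equation}\label{Dbound}
\D(S)\lesssim(M+1)^2S^{-\kappa}\qquad(S\geq1).
\end{equation}

\emph{Step 4: the moment bound.} We claim that $M\lesssim h^\alpha$. The functions $f=u-ip$ and $b=u+ip$ satisfy
\[
\p_\vp f=iJf+i\p_\zeta(J\p_\zeta u)+F_1+iF_0,\qquad\p_\vp b=-iJb-i\p_\zeta(J\p_\zeta u)+F_1-iF_0 .
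\]
Since $u=(f+b)/2$, the coupling $\frac i2\rho\p_\zeta^2b$ in the first equation is removed by passing to $f_+=f+\frac14\p_\zeta^2b$. Indeed,
\begin{equation}\label{heat}
\p_\vp f_+=iJf_++\tfrac12\rho\,\p_n^2f_++Q,
\end{equation}
where
\begin{multline*}
Q=i\p_\zeta(\zeta\p_\zeta u)-\tfrac i2\zeta\p_\zeta^2b-\tfrac i2\p_\zeta b-\tfrac i8\rho\p_\zeta^4b-\tfrac i4\p_\zeta^3(J\p_\zeta u)\\
+F_1+iF_0+\tfrac14\p_\zeta^2(F_1-iF_0).
\end{multline*}
Thus for $n\geq1$,
\[
|Q|\lesssim(\rho n^{-4}+n^{-1})\sum_{i\leq4}|Z^iU|+\sum_{i\leq2}|Z^iF| .
\]
As $\re(iJ)=-n/\sqrt2$, Kato's inequality turns \eqref{heat} into
\[
\p_\vp|f_+|\leq\tfrac12\rho\,\p_n^2|f_+|-\tfrac n{\sqrt2}|f_+|+|Q| .
\]
Integrate this against a smooth $\psi(n)\geq0$ which vanishes for $n\leq1$ and equals the concave function $n^\alpha$ for $n\geq2$. Because $\alpha<1$, the function $M_+=\int\psi|f_+|\,dn$ satisfies
\[
\p_\vp M_++\tfrac1{\sqrt2}M_+\lesssim(\rho\E_4)^{1/2}+\E_4^{1/2}+\sum_{i\leq2}\int_1^\infty n^\alpha|Z^iF|\,dn .
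\]
We estimate the three contributions to $\sup M_+$. The last term has $\vp$-integral $O(h^\alpha)$, as one sees by splitting at $n=h$ and using $\frac75>\kappa$. Owing to the damping, the second contributes $O(E_4^{1/2})$. For the first, \eqref{Dbound} and \eqref{interp} with $N=40$ give
\[
\int(\rho\E_4)^{1/2}d\vp\lesssim1+\sum_{S\text{ dyadic}}S^{1/2}\D(S)^{9/20}\lesssim(M+1)^{9/10},
\]
because $\frac9{10}\kappa>1$. The same argument, run backwards in $\vp$, applies to $f_-=b+\frac14\p_\zeta^2f$. The differences $f_+-f$ and $f_--b$, and the region $n\leq2$, contribute $O(\sup T_2)$ to $M$. Therefore $M\lesssim h^\alpha+(M+1)^{9/10}$, which proves the claim. Now $\D(S)\lesssim h^{-1}(S/h^2)^{-\kappa}$, and the first half of \eqref{tails} follows from \eqref{energy} and \eqref{interp}.

\smallskip
\emph{Step 5: duality.} Let $F'$ be a $k$-source at $\vp_1$, and let $\ell=|s(\vp_1)|$. By \eqref{wronsk},
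\begin{equation}\label{recip}
\Pi:=\int(F'|U)\,d\vp=\int(F|U')\,d\vp .
\end{equation}
We claim that
\begin{equation}\label{pair}
|\Pi|\lesssim(hk)^\alpha(h^2+k^2+\ell)^{-\kappa}.
\end{equation}
By symmetry assume $h\leq k$. For $n\geq1$, Sobolev's inequality in $\log n$ gives
\[
n^{-\alpha}|F'|\lesssim\|\jn^{-\kappa}(F',ZF')\| .
\]
Hence $|\Pi|\lesssim\|F'\|_{-\kappa,1}(M+\sup T_0)\lesssim k^{-1-\alpha}h^\alpha$, which suffices if $\ell\lesssim k^2$. If $\ell$ is large, $\W(U,U')$ equals $\pm\Pi$ between the two supports. Average it in $s$ over the middle third, and apply \eqref{nash} with splitting point $\ell^{1/2}$. By \eqref{Dbound}, $|\Pi|\lesssim(hk)^\alpha\ell^{-\kappa}$. This proves \eqref{pair}.

Let $\psi_k(n)$, $k=1,2,4,\dots$, be a smooth dyadic partition of unity, with $\psi_1$ supported in $[0,2]$. Let $H^j_Z$ be the Sobolev scale on $L^2(dn)$ defined by $Z$. Apply \eqref{pair} to $F'=k^{-1/2}\psi_k(\Psi_0,m\Psi_1)$ times an approximate identity in $\vp$, where $\Psi\in C_c^\infty((0,\infty))$. For some fixed $N_0$ we find
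\[
\|\psi_k(u,mp)(\vp)\|_{H_Z^{-N_0}}\lesssim h^{-1/2}X^\kappa,\qquad X=\frac{hk}{h^2+k^2+|s|}\leq1 .
\]
Since $\kappa>\frac54$, interpolation with \eqref{expo} for large $j$ gives
\[
\|\psi_k(u,mp)(\vp)\|_{H^1_Z}\lesssim h^{-1/2}X^{5/4}e^{-c|\vp|}.
\]
Multiplying by $k^{\mp1}$ and summing over $k$ yields \eqref{ptw}.
\end{proof}

\subsection{Dependence on the frequency}
We say that an $h$-source $F$ has \emph{direction} $\sigma\in\{\pm1\}$ if
\begin{equation}\label{directed}
\int\|\jn(F_1-i\sigma F_0)\|+\|\jn\p_n^2F_1\|\,d\vp\lesssim h^{-3/2}.
\end{equation}
Changing $\lambda$ multiplies $\rho$ by a constant. We write $\dot\Pi$ for the derivative of the pairing \eqref{recip} at $\epsilon=0$ under $\rho\mapsto(1+\epsilon)\rho$, the sources being held fixed.

\begin{proposition}\label{prop:symbol}
Let $F$ be an $h$-source at $\vp_0$ and $F'$ an $h'$-source at $\vp_1$, with $h'\leq h$. Put $s_1=s(\vp_1)$, $\ell=|s_1-s_0|$ and $\Lambda=h^2+h'^2+\ell$. Then
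\begin{equation}\label{A0}
|\Pi|\lesssim(hh')^{1/2}\Lambda^{-1}e^{-c|\vp_1-\vp_0|}.
\end{equation}
If $F$ has direction $\sigma$, then also
\begin{equation}\label{A1}
|\dot\Pi-i\sigma(s_1-s_0)\Pi|\lesssim\Lambda^{-1/8}e^{-c|\vp_1-\vp_0|}.
\end{equation}
\end{proposition}

\begin{proof}
We have $|\Pi|\lesssim\|F\|_{\beta,0}\sup\|U'\|_\beta$, the supremum being over the support of $F$. Taking $\beta=1$ if $\ell\geq h^2$ and $\beta=-1$ otherwise, \eqref{ptw} gives \eqref{A0}.

The derivative $\dot U$ has source $(\rho(u+\p_\zeta^2u),\rho p)$. So by \eqref{wronsk},
\[
\dot\Pi=\int\I\,ds,\qquad\I=\int(pp'+uu'-\p_\zeta u\,\p_\zeta u')\,d\zeta .
\]
The quantity $\I$ is a momentum flux, conserved along flat parts of the boundary. To avoid the singularities at corners we regularize it. Let $\cS=(1+\p_\zeta^2)^{-1}=(1-i\p_n^2)^{-1}$, with the Dirichlet condition at $n=0$. This operator is equal to its transpose, maps $H^{-1}$ to $H^1_0$, and has kernel $O(\min(n,n',1)e^{-|n-n'|/2})$. Set
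\[
\I_\cS=\int(p\,\cS p'+uu')\,d\zeta .
\]
We have $\p_\vp p=-J(1+\p_\zeta^2)u-\p_\zeta u-F_0$ and $(1+\p_\zeta^2)(J\cS p')=Jp'+2\p_\zeta\cS p'$. Hence all terms containing $\rho$ cancel in the derivative of $\I_\cS$, and
\[
\p_\vp\I_\cS=-\mathcal C+(F^\sharp|U')+(F'^\sharp|U),
\]
where
\[
\mathcal C=\int(u\,\p_\zeta\cS p'+u'\p_\zeta\cS p)\,d\zeta,\qquad F^\sharp=(F_1,-\cS F_0).
\]
Since $\int\I_\cS\,ds=-\int(s-s_1)\p_\vp\I_\cS\,d\vp$, we arrive at
\begin{multline}\label{five}
\dot\Pi-i\sigma(s_1-s_0)\Pi=\int(\I-\I_\cS)\,ds+\int(s-s_1)\mathcal C\,d\vp-\int(s-s_1)(F'^\sharp|U)\,d\vp\\
-\int(s-s_0)(F^\sharp|U')\,d\vp+(s_1-s_0)\int(F^\sharp-i\sigma F|U')\,d\vp .
\end{multline}
We bound each term by $h^{-1/4}(1+\ell/h^2)^{-1/8}e^{-c|\vp_1-\vp_0|}$, which gives \eqref{A1}. Recall the cutoff $\varpi$ from Step 2.

In the sine transform, $1-\cS$ has symbol $i\xi^2/(1+i\xi^2)$. Splitting $p=\varpi p+(1-\varpi)p$, and likewise $p'$, we get $\rho|\I-\I_\cS|\lesssim(\E_1\E_1')^{1/2}$. Every $\vp$ is at least half way from one of the two sources, whether distance is measured in $s$ or in $\vp$. Take the geometric mean of the two resulting bounds from \eqref{tails}. The first term of \eqref{five} is then $O(h^{-1/2}(1+\ell/h^2)^{-1/4}e^{-c|\vp_1-\vp_0|})$.

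The same splitting and Hardy's inequality give
\[
\|\p_n\cS p'\|+\|m^{-1}\cS\p_nu'\|\lesssim\|U'\|_1 .
\]
Transposing $\p_\zeta\cS$ in the second half of $\mathcal C$, we obtain $|\mathcal C|\lesssim\|U\|_0\|U'\|_1$. Also $\|U\|_{-1/2}^2\lesssim\E_1$. So by \eqref{ptw},
\begin{gather*}
|s-s_1|\,\|U'\|_1\lesssim h'^{1/2}(1+|s-s_1|/h'^2)^{-1/8}e^{-c|\vp-\vp_1|},\\
\|U\|_0\lesssim\|U\|_{-1/2}^{2/3}\|U\|_1^{1/3}\lesssim\E_1^{1/3}h^{-1/2}(1+|s-s_0|/h^2)^{-3/8}e^{-c|\vp-\vp_0|}.
\end{gather*}
By H\"older's inequality and \eqref{energy}, the second term is $O(h^{-1/3}(1+\ell/h^2)^{-1/8}e^{-c|\vp_1-\vp_0|})$.

In the third and fourth terms the factors $s-s_1$ and $s-s_0$ are bounded on the relevant supports. We have $\|F^\sharp\|_{0,0}\lesssim\|F\|_{0,0}$ and $\|U\|_0^2\lesssim\|U\|_1\|U\|_{-1}$. So these terms are $O((hh')^{-1/2}(1+\ell/h^2)^{-1/2}e^{-c|\vp_1-\vp_0|})$.

Finally, since $F_1$ vanishes at $n=0$,
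\[
F^\sharp-i\sigma F=\big(F_1-i\sigma F_0,\ -i\sigma\cS(F_1-i\sigma F_0+\p_\zeta^2F_1)\big).
\]
By \eqref{directed} and the kernel bound for $\cS$, its $\|\cdot\|_{1,0}$ norm is $O(h^{-3/2})$. So the last term is at most a constant times
\[
\ell\,(hh')^{-3/2}(1+\ell/h'^2)^{-9/8}e^{-c|\vp_1-\vp_0|}\lesssim h^{-1}(1+\ell/h^2)^{-1/8}e^{-c|\vp_1-\vp_0|}.\qedhere
\]
\end{proof}

We now apply this to $\mathcal R$. Cut $F^y$ by a locally finite smooth partition of unity $\{\eta_I\}$ on $I_y$. We take it so fine that on each piece the dilated arclength varies by at most $1$, while $r_y$ and $h_y$ vary by at most a factor of $2$. By \eqref{gest} and \eqref{Fy}, the two components of $F^y$ are bounded by $(\mu r_y)^{-1/2}e^{-cn/h_y}$ times $1+n$ and $n$ respectively, as are their derivatives under $Z$. Thus, in the original units and with $r_y,h_y$ frozen at a point of the piece,
\[
\eta_IF^y=e^{i\lambda r_y}(\mu r_y)^{-1/2}h_y^2\Big(\int\eta_I\,d\vp\Big)F_I,
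\]
where $F_I$ and $\lambda\p_\lambda F_I$ are $h_y$-sources.

Moreover, $F_I$ has direction $\sigma=\sgn a_y$. To check this, return to the notation of \eqref{gest}, and write $O_*(A)$ for $O(Ar^{-1/2}e^{-cn/h})$. We have $g_2,g_{12}=O_*(h^{-1})$ and $g_{122}=O_*(h^{-2})$. Since $g''(\varrho)=ig'(\varrho)+O_*(r^{-1})$ and $r\gtrsim h^2$,
\[
g_1+i\sigma g_{11}=g'(\varrho)\frac a\varrho\cdot\frac{(B+\zeta)^2}{\varrho(\varrho+|a|)}+O_*(r^{-1})=O_*(h^{-2}).
\]
So $F_1^y-i\sigma F_0^y=-2\zeta(g_1+i\sigma g_{11})+2i\sigma g_2$ and $\p_\zeta^2F_1^y$ are $O_*(h^{-1})$, which gives \eqref{directed}. If $a_y$ changes sign on the piece, then $h_y\lesssim1$ and either sign will do.

Decompose $F^x$ in the same way. The periodic solution $U_x$ is the sum of the $2\pi k$-translates of the solution on $\RR$, by \eqref{tails} and uniqueness. For $(\vp,\vp')\in I_y\times I_x$ and $k\in\mathbb Z$, put
\[
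\ell=|s(\vp)-s(\vp'+2\pi k)|,\qquad L=r_y+r_x+\ell,\qquad\Lambda=h_y^2+h_x^2+\mu\ell ,
\]
again in the original units, with $r_y,h_y$ taken at $\vp$ and $r_x,h_x$ at $\vp'$. Note that $L\geq|x-y|$. Set
\[
d\m_y=(\mu r_y)^{-1/2}h_y^2\,d\vp,\qquad\iint(\cdots)=\sum_ke^{-c|k|}\int_{I_y}\int_{I_x}(\cdots)\,d\m_x\,d\m_y .
\]
Proposition \ref{prop:symbol} shows that $\mathcal R$ is a sum of functions $e^{i\lambda\tilde L}A(\lambda)$, with weights dominated by the measure in $\iint$, such that
\begin{equation}\label{Rterms}
|\tilde L|\leq L,\qquad|A|\lesssim(h_xh_y)^{1/2}\Lambda^{-1},\qquad|\lambda A'|\lesssim\Lambda^{-1/8}.
\end{equation}
Here $\tilde L=r_x+r_y\pm\ell$, the sign being determined by the direction of the source with the larger $h$.

\subsection{Proving the dispersive estimates}
The sums are controlled by three consequences of convexity.

\begin{lemma}\label{lem:geom}
Omit the subscript $y$ and work on $I_y$. If $q>\frac12$ and $|\omega_*|\leq\frac\pi2$, then
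\begin{equation}\label{mass}
\int(\mu r)^{1/2}\big(1+\mu r(\omega-\omega_*)^2\big)^{-q}d\vp\lesssim_q1 .
\end{equation}
The set where $h\geq k$ has measure $O(1/k)$. If $f\geq0$ is integrable on $(0,\infty)$ and $Xf(X)$ is bounded, then
\begin{equation}\label{bint}
\int\frac r{\sqrt t}\,f\Big(\frac{|b|}{\sqrt t}\Big)d\vp\lesssim_f1 .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{omega}, $d\vp\leq d\omega$. This gives the second claim, as $\theta=\cos\omega$. As $|\omega|$ increases, $r$ increases and $|b|$ decreases. Together with $r\,d\vp\leq|db|+|b|\,d\vp$, this gives \eqref{bint}.

For \eqref{mass} it suffices to treat $\omega,\omega_*\geq0$. Where $\omega\geq\omega_*$, substitute $X=(\mu r)^{1/2}(\omega-\omega_*)$, for which $dX\geq(\mu r)^{1/2}d\omega$. Where $\omega\leq\omega_*$, put $\tilde\theta=\frac\pi2-\omega$. If $\tilde\theta\leq2(\frac\pi2-\omega_*)$, the two monotonicity properties show that $r\approx r(\omega_*)$, and the bound is clear. Otherwise $\omega_*-\omega\geq\tilde\theta/2$. We then substitute $X=(\mu|b|\tilde\theta)^{1/2}\approx(\mu r)^{1/2}\tilde\theta$, for which $dX/d\tilde\theta\gtrsim(\mu r)^{1/2}$.
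\end{proof}

Taking $\omega_*=\pm\frac\pi2$ shows that $\m_x$ and $\m_y$ have mass $O(1)$. Also
\begin{equation}\label{kmass}
\int_{I_x\cap I_y}k_\mu\,d\vp\lesssim1 .
\end{equation}
Indeed, $\omega_x$ and $\omega_y$ both increase. So $|\vartheta|\geq|\omega_x-\omega_x^*|+|\omega_y-\omega_y^*|$, where the stars denote values at the point of the closed arc at which $|\vartheta|$ is least.

Next we claim that, for every $R>0$,
\begin{gather}
\iint1_{L\geq R}\,(h_xh_y)^{1/2}\Lambda^{-1}\lesssim(\mu R)^{-1/2},\label{sumA}\\
\iint\Lambda^{-1/8}\log(2+\mu L)\lesssim(\mu\delta)^{-1/40}.\label{sumB}
\end{gather}
Where $\ell\geq R/3$, the integrand in \eqref{sumA} is $O((\mu R)^{-1/2})$. Where $r_x\geq R/3$, we have
\[
(h_xh_y)^{1/2}\Lambda^{-1}d\m_x\lesssim(\mu R)^{-1/2}h_x\min(h_x/h_y,h_y/h_x)^{1/2}d\vp' .
\]
Its integral is $O((\mu R)^{-1/2})$, by a dyadic decomposition in $h_x$ and the second claim of the lemma. The case $r_y\geq R/3$ is symmetric. The integrand in \eqref{sumB} is dominated by the product of $h_y^{-1/10}\log(2+\mu r_y)$ and the same expression for $x$. Since
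\[
h^{-1/10}d\m\approx(\mu r)^{-1/20}(\mu r)^{1/2}(1+\mu r\theta^2)^{-19/20}d\vp,
\]
\eqref{sumB} follows from \eqref{mass}.

\smallskip
\emph{Proof of \eqref{redW}.} The bound on $G_\mu$ follows from Proposition \ref{prop:decomp}, \eqref{kmass} and \eqref{sumA}, because always $L\geq|x-y|$. For the wave kernel, the parts with $L\geq t/2$ contribute $O(\mu^2(\mu t)^{-1/2})$ in the same way. In the parts with $L<t/2$ we integrate by parts once in $\lambda$. By \eqref{kmass} and \eqref{sumB} they contribute $O(\mu^2(\mu t)^{-1})$.

\smallskip
\emph{Proof of \eqref{redS}.} Let $h_t=\sqrt t\,\mu\geq1$, and suppose that $|A|\leq A_0$ and $|\lambda A'|\leq A_1$. Integrate by parts once, outside a $t^{-1/2}$-neighborhood of the critical point if there is one. This gives
\begin{multline}\label{osc}
t\,\Big|\int\chi(\lambda/\mu)e^{-it\lambda^2\pm i\lambda\tilde L}A(\lambda)\lambda\,d\lambda\Big|\\
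\lesssim A_0+A_1+1_{|\tilde L|\approx t\mu}\big(h_tA_0+A_1\log(2+h_t)\big).
\end{multline}
For a term of type (I), the right side is $O((\mu\delta)^{-1/2}+1_{L\approx t\mu})$. This is summable over the admissible dyadic $\mu$.

For type (II) we get the same quantity multiplied by $k_\mu$. By \eqref{kmass}, it remains to bound $\sum_\mu\int1_{L\approx t\mu}k_\mu\,d\vp$. Let $L_0=|x-y|+\delta(x)+\delta(y)$. The part where $L\leq CL_0$ involves $O(1)$ values of $\mu$, since $L\geq L_0/2$. Where $L\gg L_0$ we have $r_x\approx r_y\approx t\mu$. There the vectors $z-x$ and $z-y$ are nearly parallel. They are also nearly tangent, because $|b_y|\leq\delta(y)$ on $I_y$. Hence $|\vartheta|\geq1$ and
\[
k_\mu\lesssim(r_y/\sqrt t)(1+b_y^2/t)^{-1}.
\]
For each $\vp$ only $O(1)$ values of $\mu$ occur, so \eqref{bint} applies.

For $\mathcal R$ we use \eqref{Rterms}. When $|\tilde L|\approx t\mu$ we have $L\gtrsim t\mu$, and so $h_t^2\lesssim\mu L$. Thus \eqref{sumB} disposes of every term of \eqref{osc} except $h_tA_0$. We are left with
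\begin{equation}\label{last}
\sum_\mu\iint1_{L\gtrsim t\mu}\,h_t(h_xh_y)^{1/2}\Lambda^{-1}.
\end{equation}
By \eqref{sumA} with $R=|x-y|$, the frequencies with $t\mu\leq C|x-y|$ contribute $\sum(t\mu/|x-y|)^{1/2}\lesssim1$. For the others, $|r_x-r_y|\leq|x-y|+\ell$ implies that either $\min(r_x,r_y)\geq ct\mu$ or $\ell\geq ct\mu$. In the first case we use $\Lambda\geq h_xh_y$. In the second we use $\Lambda\gtrsim(h_x+h_t)(h_y+h_t)$. In both cases the integrand is $O(\gamma_x\gamma_y)$, where
\[
\gamma_y=(h_t/h_y)^{1/2}\ \text{ if }r_y\geq ct\mu,\qquad\gamma_y=(h_y/h_t)^{1/2}\ \text{ otherwise}.
\]
So it is enough to show that $\sum_\mu\int\gamma_y\,d\m_y\lesssim1$.

Fix $\vp$, and put $X=|b_y|/\sqrt t$, $Y=t\mu/r_y$ and $\mathsf h=\min(X^{-1},Y^{1/2})$. Then $h_y\approx\mathsf h\,r_y/\sqrt t$ and $h_t=Yr_y/\sqrt t$. It follows that $\gamma_y\,d\m_y\approx(r_y/\sqrt t)\,\mathsf h^{3/2}d\vp$ for $Y\lesssim1$, and $\gamma_y\,d\m_y\approx(r_y/\sqrt t)\,\mathsf h^{5/2}Y^{-1}d\vp$ for $Y\gtrsim1$. Summing over dyadic $Y$,
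\[
\sum_\mu\gamma_y\,d\m_y\lesssim\frac{r_y}{\sqrt t}\cdot\frac{\log(2+X)}{X^{1/2}(1+X)}\,d\vp .
\]
By \eqref{bint} this has bounded integral, so \eqref{last} is $O(1)$. Together with the appendix, this proves Theorem \ref{thm:redux}, and with it Theorem \ref{thm:main}. \qed

\section{Failure of dispersion in higher dimensions}

In this section we prove Theorem \ref{thm:counter}. Write $x=(X,x_d)$ with $X\in\RR^{d-1}$. A nearly flat mirror $x_d=-\Phi(X)/\lambda$ multiplies a normally incident wave of frequency $\lambda$ by $\mp e^{2i\Phi}$. We first show that a convex $\Phi$ can produce arbitrarily large amplification.

\begin{lemma}\label{lem:profile}
For every $A>0$ there are $a\in C_c^\infty(\RR^{d-1})$ and a smooth convex function $\Phi$, vanishing for $|X|\leq1$ and with positive definite Hessian for $|X|>1$, such that
\[
\|e^{i\Delta}(e^{2i\Phi}a)\|_{L^\infty}>A\|e^{-i\Delta}a\|_{L^1}.
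\]
\end{lemma}

\begin{proof}
For fixed $a$, the inequality is stable under locally uniform perturbations of $\Phi$. So it suffices to find a convex $\Phi$ vanishing for $|X|\leq2$. We then mollify it, and add a small multiple of a fixed smooth convex function which vanishes on the unit ball and has positive definite Hessian outside it. We may also assume $d=3$, since in higher dimensions we can let $\Phi$ be independent of the extra variables and multiply $a$ by a fixed bump function of them.

Let $r=|X|$ and $\Psi(r)=r^2/2+2\Phi$. We take $\Psi(0)=0$ and $\Psi'=r+r_j$ on $(r_j,r_{j+1})$, where
\[
0=r_0<r_1<\dots<r_N<r_{N+1}=\infty .
\]
Then $\Phi$ is convex. Let $r_1=2\sqrt\pi$, and for $1\leq j<N$ choose $r_{j+1}\in[2r_j,3r_j]$ so that $\Psi(r_{j+1})\in2\pi\mathbb Z$. This is possible because $\Psi$ increases by more than $2\pi$ on that interval.

Let $a=e^{ir^2/4}a_0(r/r_N)$, where $a_0$ is a fixed cutoff equal to $1$ on $[0,1]$. By the formula for the free kernel, $\|e^{-i\Delta}a\|_{L^1}$ does not depend on $N$, and
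\[
e^{i\Delta}(e^{2i\Phi}a)(0)=\frac1{2i}\int_0^\infty e^{i\Psi}a_0(r/r_N)\,r\,dr .
\]
Put $q=a_0(r/r_N)\,r/\Psi'$. An integration by parts shows that the integral equals
\[
i+i\sum_{j=1}^N\Big(\frac12-\frac{r_j}{r_j+r_{j-1}}\Big)+i\int_{r_1}^\infty e^{i\Psi}q'\,dr ,
\]
where $q'$ is the pointwise derivative. Each summand is at most $-\frac16$. Between the $r_j$ we have $q'=O(r^{-1})$ and $q''=O(r^{-2})$. A second integration by parts therefore bounds the last integral by $C\sum r_j^{-2}\lesssim1$. It remains to take $N$ large.
\end{proof}

\begin{lemma}\label{lem:mirror}
Let $A,a,\Phi$ be as above, with $a$ supported in $|X|<B$. There are $\lambda_0,\eta>0$ with the following property. Suppose that $\lambda\geq\lambda_0$, and that $\K\subset\{x_d\leq0\}$ is a smooth convex body whose upper boundary over $|X|\leq B$ is the graph $x_d=-\tilde\Phi(X)/\lambda$, where $\|\tilde\Phi-\Phi\|_{C^3(|X|\leq B)}\leq\eta$. Then
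\[
\|e^{-2iH}\|_{L^1\to L^\infty}\geq cA
\]
for either boundary condition, with an absolute constant $c>0$.
\end{lemma}

\begin{proof}
Fix a nonzero $b\in C_c^\infty((-1,1))$, and consider the free solutions
\[
v_{\rm in}=e^{it\Delta}\big(a(X)b(x_d)e^{-i\lambda x_d}\big),\qquad v_{\rm out}=e^{it\Delta}\big(e^{2i\tilde\Phi}a(X)b(-x_d)e^{i\lambda x_d}\big).
\]
Let $u$ be the solution in $\Omega$ with $u(-1)=v_{\rm in}(-1)|_\Omega$. We claim that
\begin{equation}\label{reflect}
u(1)=\mp v_{\rm out}(1)+O_{L^2(\Omega)}(\lambda^{-1}),
\end{equation}
with the upper sign for the Dirichlet condition. The constant may depend on $a,b,\Phi$, but not on $\K$.

For $-1\leq t\leq-1/\lambda$, the packet $v_{\rm in}$ is centered at height $2\lambda|t|\geq2$. By Galilean invariance and nonstationary phase, it is $O(\lambda^{-\infty})$ in $H^1(\{x_d\leq\frac12\})$. Multiply it by a cutoff in $x_d$ which vanishes for $x_d\leq\frac14$ and equals $1$ for $x_d\geq\frac12$. Duhamel's formula then gives $u(-1/\lambda)=v_{\rm in}(-1/\lambda)+O_{L^2}(\lambda^{-\infty})$. The same reasoning applies to $v_{\rm out}$ on $[1/\lambda,1]$.

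For $|t|\leq1/\lambda$, put $Y=x_d+\tilde\Phi/\lambda$. On $Y\geq0$ define
\[
u_0=e^{-i\lambda^2t+i\tilde\Phi}a(X)\Big(b\big(Y-\tfrac{\tilde\Phi}\lambda+2\lambda t\big)e^{-i\lambda Y}\mp b\big(-Y-\tfrac{\tilde\Phi}\lambda+2\lambda t\big)e^{i\lambda Y}\Big),
\]
and let $u_0=0$ elsewhere in $\Omega$. In $(i\p_t+\Delta)u_0$ the terms of order $\lambda^2$ and $\lambda$ cancel, so this function is $O(1)$ in $L^2$. With the upper sign, $u_0$ is odd in $Y$ and satisfies the Dirichlet condition. With the lower sign it is even in $Y$, and its normal derivative is $O(\lambda^{-1})$. We correct this by subtracting $Y\varpi(\lambda Y)$ times the normal derivative divided by $|\nabla Y|$. The correction is $O(\lambda^{-2})$, and $i\p_t+\Delta$ applied to it is $O(1)$.

At $t=-1/\lambda$ and $t=1/\lambda$, the function $u_0$ agrees with $v_{\rm in}$ and $\mp v_{\rm out}$ respectively, up to $O_{L^2}(\lambda^{-1})$. As the time interval has length $2/\lambda$, \eqref{reflect} follows.

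Now $\|u(-1)\|_{L^1}\leq\|e^{-i\Delta}a\|_{L^1}\|e^{-i\p^2}b\|_{L^1}$. Translate by $2\lambda$ in $x_d$ and remove a unimodular factor. Then $u(1)$ is within $O(\lambda^{-1}+\eta)$, in $L^2$ of any fixed ball, of the fixed continuous function
\[
e^{i\Delta}(e^{2i\Phi}a)(X)\,(e^{i\p^2}b)(-x_d).
\]
So $\|u(1)\|_{L^\infty}$ is at least half the supremum of this function once $\lambda$ is large and $\eta$ is small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:counter}]
Let $\Phi_j$, $B_j\geq2$ and $\eta_j$ correspond to $A=j$. Set $\rho_0=\frac12$ and $\rho_j=\rho_{j-1}/B_j$, and define
\[
\phi(X)=\sum_{j\geq1}\frac{\rho_j}{\lambda_j}\Phi_j(X/\rho_j).
\]
After dilation by $1/\rho_j$, the graph of $-\phi$ over $|X|\leq B_j$ becomes the graph of $-\tilde\Phi_j/\lambda_j$. Here $\tilde\Phi_j-\Phi_j$ consists only of the terms with index greater than $j$, since the earlier ones vanish there. Choose the $\lambda_j$ successively, each so large that three conditions hold: it exceeds the threshold in Lemma \ref{lem:mirror}; the $j$th term of $\phi$ has $C^j$ norm at most $2^{-j}$ on $|X|\leq j$; and this term contributes at most $2^{-j}\eta_i$ to $\|\tilde\Phi_i-\Phi_i\|_{C^3(|X|\leq B_i)}$ for each $i<j$. Then $\phi$ is smooth, convex and nonnegative, $\phi(0)=0$, and the Hessian of $\phi$ is positive definite for $X\neq0$.

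Let $\psi$ be a smooth convex function on $\RR^d$ with superlinear growth, which vanishes for $|x|\leq1$ and has positive definite Hessian for $|x|>1$. Put
\[
\K=\{x:\ x_d+\phi(X)+\psi(x)\leq0\}.
\]
This is a smooth compact convex body in $\{x_d\leq0\}$, and its curvature is positive away from the origin. Near the origin its boundary is the graph of $-\phi$. The quantity $|t|^{d/2}\|e^{-itH}\|_{L^1\to L^\infty}$ is invariant under parabolic rescaling. By Lemma \ref{lem:mirror} it is at least $cj$ at $t=2\rho_j^2$, for all large $j$.
\end{proof}

\appendix
\section{Low frequencies}

Here we prove Theorem \ref{thm:redux} for $\mu D\leq1$. Place the origin in $\K$ and dilate so that $\mu=1$. Then $\K$ lies in the closed unit disc. Let $B_r=\{|x|<r\}$, and let $R(\lambda)$ be the meromorphic continuation of the outgoing resolvent; see \cite[Chapter 4]{DZ} for this and for Rellich's uniqueness theorem. Let $\phi\in C_c^\infty(B_2)$ equal $1$ near $\overline{B_1}$.

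We claim that $R(\lambda)$ is holomorphic and bounded on $L^2(\Omega\cap B_{12})$ in a complex neighborhood of $[\frac12,2]$, with both the neighborhood and the bound independent of $\K$. If not, there are obstacles $\K_j$, frequencies $\lambda_j\to\lambda\in[\frac12,2]$, and outgoing functions $u_j$, extended by zero to $\K_j$, such that $\|u_j\|_{L^2(B_{13})}=1$ and $f_j=(-\Delta-\lambda_j^2)u_j$ is supported in $\overline{B_{12}}\setminus\K_j$ and tends to $0$ in $L^2$. The function $(1-\phi)u_j$ is the free outgoing resolvent applied to $(1-\phi)f_j+[\Delta,\phi]u_j$. So $u_j$ is bounded in $L^2_{\rm loc}$, and hence in $H^1_{\rm loc}$.

Along a subsequence, $\K_j$ converges to a convex set $\K_\infty$ and $u_j\to u$ in $L^2_{\rm loc}$. The limit is an outgoing solution outside $\K_\infty$, and it vanishes in the interior of $\K_\infty$. By Green's formula it has zero flux through large circles. Rellich's theorem and unique continuation give $u=0$ almost everywhere, which contradicts the normalization. This proves the claim.

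If $v$ is a Dirichlet solution of the Helmholtz equation near $x$, then $|v|$, extended by zero, satisfies $-\Delta|v|\leq C|v|$. So $|v(x)|$ is bounded by a local $L^2$ norm, uniformly in $\K$. For $|y|\geq5$, writing $g_y=g(\lambda(\cdot-y))$, we have
\[
G_\lambda(\cdot,y)=(1-\phi)g_y-R(\lambda)[\Delta,\phi]g_y .
\]
Let $L=|x|+|y|$. In the complex neighborhood above, the following three functions are holomorphic and $O((1+L)^{-1/2}|e^{i\lambda L}|)$:
\begin{itemize}
\item $G_\lambda(x,y)$, if $|x|\leq5$ and $|y|\geq10$, or the reverse;
\item $G_\lambda(x,y)-g(\lambda(x-y))$, if $|x|,|y|\geq5$;
\item the kernel of $R(\lambda)-R(\bar\lambda)^*$, if $|x|,|y|\leq10$.
\end{itemize}
For the second we use the free representation of $(1-\phi)R(\lambda)[\Delta,\phi]g_y$. For the third we use that the kernel solves the Helmholtz equation in each variable. The three cases cover all $x,y$, and the first two give the bound on $G_\mu$ in \eqref{redW}.

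Undo the dilation. By Cauchy's estimates, $\im G_\lambda(x,y)$ is a sum of boundedly many functions $e^{\pm i\lambda L}A(\lambda)$ satisfying
\[
|\p_\lambda^jA|\lesssim\mu^{-j}(1+\mu L)^{-1/2}\qquad\text{for all }j,
\]
where $L$ is $|x|+|y|$ or $|x-y|$. The free term $\im g(\lambda(x-y))$ has this form at every frequency. For $t\mu^2\geq1$, van der Corput's lemma and two integrations by parts bound the contribution of such a function to \eqref{stone} by
\[
Ct^{-1}\big(1_{L\approx t\mu}+(t\mu^2)^{-1}\big),
\]
which is summable over dyadic $\mu\geq t^{-1/2}$. Its contribution to $K^{\rm w}_\mu$ is $O(\mu^2(\mu t)^{-1/2})$. This is immediate if $L\geq t/2$, and follows from one integration by parts otherwise. \qed

\end{document}
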